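\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Forcing patterns of quadratic residues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For which positive integers $a<b$ does every large prime have three quadratic residues $r,r+a,r+b$, with $r$ below a bound that does not depend on the prime? Emma Lehmer raised this question and found congruence obstructions modulo 3, 5 and 7. Guy's problem collection asks whether there are any others, whether the bound can be estimated in terms of $a$ and $b$, and what happens for four residues.

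We show that there are no other obstructions, and that in all the remaining cases one can take $r\le b^C$ for an absolute constant $C$. In particular, this proves Lehmer's conjecture that a bound exists when $a$ and $b$ are squares. The estimate rests on an inverse theorem for two-point correlations of multiplicative functions, with shifts as large as a small power of the range. We also show that a pattern of four residues is forced if and only if it meets no local obstruction at a prime $p\le 113$.
\end{abstract}

\keywords{Quadratic residues, completely multiplicative functions, sign patterns, Elliott's conjecture}
\subjclass[2020]{Primary 11A15; Secondary 11N37, 11N64.}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{A problem of Emma Lehmer}

Let $p$ be a large prime, and suppose we want quadratic residues of the form $r,r+5,r+23$. A short search always succeeds. If 6 is a residue we take $1,6,24$, and if 3 is a residue we take $4,9,27$. If neither is, then 2 is a residue. Now $2,7,25$ works if 7 is a residue, and $13,18,36$ works if 13 is. Finally, if $3,7,13$ are all nonresidues, then $16,21,39$ are all residues. Thus $r\le16$ suffices, however large $p$ may be.

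The triple $r,r+1,r+2$ behaves differently. Given $R$, there are infinitely many primes $p$ such that $\leg np=\leg n3$ for all $n\le R+2$ prime to 3. For these primes no $r\le R$ works, since one of the three numbers is 2 modulo 3.

\begin{definition}
A \emph{pattern} is a finite set $S$ of at least two integers, with least element 0. We write $\Omega(S)$ for the least $R$ such that, for every sufficiently large prime $p$, there is a positive integer $r\le R$ for which all the numbers $r+s$, $s\in S$, are quadratic residues modulo $p$. If there is no such $R$, then $\Omega(S)=\infty$. We abbreviate $\Omega(\{0,a,b\})$ by $\Omega(a,b)$, and similarly for longer patterns.
\end{definition}

The problem of deciding when $\Omega(a,b)$ is finite is due to Emma Lehmer; see \cite{Lehmer83} and \cite[problem F6]{Guy}, from which the first example above is taken. She showed that $\Omega(a,b)=\infty$ for the following pairs.

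\begin{definition}
A pair $0<a<b$ is \emph{exceptional} if and only if the set $\{a,b\}$ is congruent
\begin{enumerate}
\item to $\{1,2\}$ modulo 3, or
\item to $\{1,3\}$, $\{2,3\}$ or $\{2,4\}$ modulo 5, or
\item to $\{1,5\}$, $\{2,3\}$ or $\{4,6\}$ modulo 7.
\end{enumerate}
\end{definition}

\subsection{The general question}

The argument for $(5,23)$ depends on numerical coincidences, and gives no hint of how to treat infinitely many pairs at once. The following questions are recorded in \cite[problem F6]{Guy}, along with Lehmer's conjecture that $\Omega(a,b)$ is finite whenever $a$ and $b$ are squares.

\begin{question}\label{q:main}
Let $0<a<b$.
\begin{enumerate}
\item Is $\Omega(a,b)$ finite whenever $(a,b)$ is not exceptional?
\item Can it be bounded in terms of $a$ and $b$?
\item What happens for patterns of four residues?
\end{enumerate}
\end{question}

We answer all three parts.

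\subsection{Runs of residues and correlations}

Most earlier work concerns consecutive integers, beginning with Lehmer and Lehmer \cite{LL62}. The work closest to ours is the proof of Hudson's conjecture by Klurman, Mangerel and Ter\"av\"ainen \cite{KMTElliott}. They determine the completely multiplicative $\pm1$-valued functions that never equal 1 at four consecutive integers. They treat separately the functions that resemble a real character and those that do not, using correlation estimates for the latter. We make the same division. Once the local analysis of section \ref{sec:local} is in place, the known estimates for fixed shifts \cite{Tao16,TT19,KMTElliott} suffice for the finiteness statements.

Part (2) of question \ref{q:main} needs more, since a polynomial bound requires shifts as large as a power of the range of summation. Tao's logarithmic two-point theorem \cite{Tao16} and the recent version for ordinary averages \cite{OpenAI} concern fixed shifts. Tao and Ter\"av\"ainen \cite{TT25}, building on Helfgott and Radziwi\l\l\ \cite{HR} and on Pilatte \cite{Pilatte}, allow shifts up to a small power of $\log x$. For the Liouville function, Guo \cite{Guo} obtains quantitative bounds for much larger shifts outside an exceptional set. He combines a decoupling inequality from \cite{TT25} with a theorem on short progressions from \cite{KMTAP}. We use a combination of the same kind, but we have to cover every function and every shift.

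For three-point correlations with large shifts we need no analytic estimate. A polynomial identity takes its place.

\subsection{Organization of this paper}

In section \ref{sec:local} we restate the problem in terms of multiplicative functions, identify the local obstructions, and deal with functions close to a real character. Section \ref{sec:decoupling} proves the decoupling inequality we need, and section \ref{sec:correlations} applies it to correlations. We return to patterns in section \ref{sec:forced}, and list some questions in section \ref{sec:questions}.

Our main result settles the first two parts of question \ref{q:main}.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that $\Omega(a,b)\le b^C$ for every pair $0<a<b$ that is not exceptional. Hence $\Omega(a,b)=\infty$ if and only if $(a,b)$ is exceptional.
\end{theorem}

\begin{proof}
See \S\,\ref{subs:triples}.
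\end{proof}

Each of the seven sets in the definition of an exceptional pair contains a nonresidue of its modulus, so Lehmer's conjecture follows. We make no attempt to compute $C$. Proposition \ref{prop:lower} shows that $b^C$ cannot be replaced by any power of $\log b$.

For the third part we use the notion of a pattern that is \emph{admissible at a prime}, see definition \ref{def:admissible}. Checking it is a finite computation.

\begin{theorem}\label{thm:four}
If $|S|=4$, then $\Omega(S)$ is finite if and only if $S$ is admissible at every prime $p\le113$.
\end{theorem}

\begin{proof}
See \S\,\ref{subs:four}.
\end{proof}

Let $\cM$ be the set of completely multiplicative functions $f\colon\Z^+\to\{-1,1\}$, and write
$$ \E_x G(n)=\Bigl(\sum_{x<n\le x^2}\frac1n\Bigr)^{-1}\sum_{x<n\le x^2}\frac{G(n)}n. $$
For $f\in\cM$ and a real Dirichlet character $\chi$, put
$$ \mathcal D(f,\chi;x)=\sum_{p\le x,\ f(p)\chi(p)=-1}\frac1p. $$
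The analytic ingredient of theorem \ref{thm:main} is the following.

\begin{theorem}\label{thm:two}
For every $\eps>0$ there are a positive integer $D$ and positive reals $A,c,x_0$ with the following property. If $f\in\cM$, $x\ge x_0$, $1\le h\le x^c$ and
$$ |\E_xf(n)f(n+h)|\ge\eps, $$
then $\mathcal D(f,\chi;x)\le A$ for some real character $\chi$ whose modulus divides $Dh$.
\end{theorem}

\begin{proof}
See \S\,\ref{subs:twoproof}.
\end{proof}

Throughout, $p$ denotes a prime, $v_p$ is the $p$-adic valuation, $\varphi$ is Euler's function, and $e(t)=e^{2\pi it}$.

\section{Local conditions}\label{sec:local}

\subsection{Signs and admissible patterns}

Say that $f\in\cM$ \emph{realizes $S$ at $r$} if $f(r+s)=1$ for all $s\in S$. The following reformulation is standard.

\begin{lemma}\label{lem:translate}
We have $\Omega(S)\le R$ if and only if every $f\in\cM$ realizes $S$ at some $r\le R$. Also, $\Omega(S)$ is finite if and only if every $f\in\cM$ realizes $S$ somewhere.
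\end{lemma}

\begin{proof}
Let $R'=R+\max S$. The Legendre symbol modulo any prime $p>R'$ agrees on $[1,R']$ with a member of $\cM$. Conversely, by quadratic reciprocity and Dirichlet's theorem, every $f\in\cM$ agrees on $[1,R']$ with infinitely many Legendre symbols. This proves the first claim. The second follows because $\cM$ is compact in the product topology, and the functions realizing $S$ at a given $r$ form an open set.
\end{proof}

\begin{definition}\label{def:admissible}
A \emph{$p$-adic sign} is a homomorphism $\psi\colon\mathbb Q_p^*\to\{-1,1\}$. A pattern $S$ is \emph{admissible at $p$} if and only if for every $p$-adic sign $\psi$ there is an $x\in\Z_p$ such that $x+s\ne0$ and $\psi(x+s)=1$ for all $s\in S$. It is \emph{admissible} if and only if it is admissible at every prime.
\end{definition}

A sign is specified by the value $\psi(p)$ and by its restriction to the units. The latter is an arbitrary real character modulo $p$, or modulo 8 if $p=2$. In particular, $\psi$ is trivial on $1+p^3\Z_p$. The restriction of $\psi$ to $\Z^+$ belongs to $\cM$, so lemma \ref{lem:translate} gives
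\begin{equation}\label{eq:necessary}
\Omega(S)<\infty\quad\Longrightarrow\quad S\text{ is admissible}.
\end{equation}

Let $\Delta$ be the product of the differences $s'-s$, for $s<s'$ in $S$.

\begin{lemma}\label{lem:precision}
Let $S$ be admissible at $p$, let $\psi$ be a $p$-adic sign, and let $v=v_p(\Delta)$. There is a residue class modulo $p^{v+7}$ whose members $r$ satisfy $\psi(r+s)=1$ and $v_p(r+s)\le v+4$ for all $s\in S$.
\end{lemma}

\begin{proof}
Take $x$ as in definition \ref{def:admissible}. Whenever $v_p(x+s_0)\ge v+3$, we have $x+s\in(s-s_0)(1+p^3\Z_p)$ for all $s\ne s_0$ in $S$. Hence, if $v_p(x+s_0)\ge v+5$, we can move $x$ so that $x+s_0$ is divided by $p^2$, without changing any of the values $\psi(x+s)$. Repeating this, we reach an $x$ with $v_p(x+s)\le v+4$ for all $s$. If $r\equiv x\pmod{p^{v+7}}$, then $(r+s)/(x+s)\in1+p^3\Z_p$ for all $s$.
\end{proof}

\subsection{Admissible triples}

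\begin{proposition}\label{prop:local}
The pattern $\{0,a,b\}$ is admissible if and only if $(a,b)$ is not exceptional.
\end{proposition}

\begin{proof}
Fix $p$ and a $p$-adic sign $\psi$. We may translate $S=\{0,a,b\}$ freely.

Suppose first that $\psi$ is trivial on the units. Some class modulo $p$ contains at most one element of $S$. So we can choose $x$ such that each $x+s$ is a unit or equals $p^2$, and we are done.

From now on the restriction of $\psi$ to the units has conductor $p^j>1$. Here $j=1$ for odd $p$, and $j\in\{2,3\}$ for $p=2$. By the definition of the conductor,
\begin{equation}\label{eq:free}
\psi\text{ takes both values on every nonunit class modulo }p^j.
\end{equation}

\emph{Case 1: $p$ is odd and $S$ meets three classes modulo $p$.} By \eqref{eq:free}, a suitable $x$ exists if and only if some translate of $S$ contains no nonresidue modulo $p$. By Hasse's bound for cubic character sums,
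\begin{equation}\label{eq:hasse}
\sum_{x\bmod p}\ \prod_{s\in S}\Bigl(1+\leg{x+s}p\Bigr)\ge p-3-2\sqrt p.
\end{equation}
This is positive for $p\ge11$, so such a translate exists. For $p=3$ it never exists. For $p=5$ it must be $\{0,1,4\}$. There are two translation classes of triples modulo 5, and the missing one is that of $\{0,1,3\}$. For $p=7$ the translate must lie in $\{0,1,2,4\}$. The four triples in this set represent four of the five translation classes, and the missing one is that of $\{0,2,3\}$. The members of the missing classes that contain 0 give exactly the exceptional pairs.

\emph{Case 2: $p$ is odd and $S$ meets at most two classes.} If it meets only one, make all the $x+s$ congruent to 1. Otherwise, write $S=\{0,ph,c\}$ with $p\nmid c$. If $-c$ is a residue, take $x\equiv-c$ and apply \eqref{eq:free} to $x+c$. If it is not, the number of $x$ modulo $p$ for which $x$ and $x+c$ are nonzero residues is
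$$ \frac14\Bigl(p-3-\leg cp-\leg{-c}p\Bigr)\ge\frac{p-3}4. $$
This leaves only $p=3$ and $c\equiv1\pmod3$. Let $\sigma=\psi(3)$ and take $x=3y$. We need $\psi(y)=\psi(y+h)=\sigma$. Since $\psi(\sigma)=\sigma$, we can take $y=\sigma$, $9\sigma$ or $9\sigma-h$, according as $h\equiv0$, $\sigma$ or $-\sigma$ modulo 3.

\emph{Case 3: $p=2$.} We show that for either $\sigma\in\{-1,1\}$ there is an $x$ with $\psi(x+s)=\sigma$ for all $s\in S$. If the elements of $S$ have the same parity, write $S=2S'$ and pass to $S'$ and $\sigma\psi(2)$. Thus we may assume that $S=\{0,2h,c\}$ with $c$ odd. Note that $\psi(u+2^{j-1})=-\psi(u)$ for odd $u$.

Suppose that $2h\not\equiv2^{j-1}\pmod{2^j}$. Then there is an odd class $x$ modulo $2^j$ with $\psi(x)=\psi(x+2h)=\sigma$. This is clear if $2^j\mid2h$. Otherwise $j=3$ and $h$ is odd, and it holds because the two odd classes modulo 8 on which $\psi=\sigma$ differ by $\pm2$. Now apply \eqref{eq:free} to $x+c$.

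Finally, suppose that $2h=2^{j-1}h'$ with $h'$ odd, and take $x=2^{j-1}y$. Fix the parity of $y$ so that $\psi(x+c)=\sigma$. One of $y,y+h'$ is then odd, and we choose its class modulo $2^j$ so that its sign is $\sigma\psi(2)^{j-1}$. The other is even, and by \eqref{eq:free} we can give it the same sign.
\end{proof}

\subsection{Functions close to a real character}

For such functions admissibility is all that matters. It is important below that we only assume closeness up to a power of $qb$.

\begin{proposition}\label{prop:close}
For every $A>0$ there is a $K$ with the following property. Let $S$ be admissible, with $|S|\le4$ and $\max S=b$. Let $f\in\cM$, let $\chi$ be a real character modulo $q$, and let $x\ge(2qb)^K$. If $\mathcal D(f,\chi;x)\le A$, then $f$ realizes $S$ at some $r\le x$.
\end{proposition}

\begin{proof}
Let $B$ be the set of prime divisors of $6q\Delta$. For $p\in B$, let $\chi_p$ be the $p$-component of $\chi$, which is trivial if $p\nmid q$. Let $\psi_p$ be the $p$-adic sign that agrees with $\chi_p$ on the units and satisfies
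$$ \psi_p(p)=f(p)\prod_{p'\in B,\ p'\ne p}\chi_{p'}(p). $$
The function $F=\prod_{p\in B}\psi_p\in\cM$ agrees with $f$ at the primes in $B$, and with $\chi$ at all other primes. Hence $f(n)=F(n)$ whenever $n$ has no prime factor in
$$ E=\{p\notin B:f(p)\chi(p)=-1\}. $$

Let $Q=\prod_{p\in B}p^{v_p(\Delta)+7}$. Since $b\le\Delta\le b^6$, we have $b\le Q\le(2qb)^{48}$. By lemma \ref{lem:precision} and the Chinese remainder theorem, there is an $r_0\in[1,Q]$ such that $F$ realizes $S$ at $r=Qm+r_0$ for every $m\ge1$. Moreover,
$$ r+s=d_s(Q_sm+c_s), $$
where $d_sQ_s=Q$, $\gcd(Q_s,c_s)=1$, and $Q_s$ has the same prime factors as $Q$. We look for $m\le Y$ such that no $r+s$ has a prime factor in $E$. Here $Y\ge Q^2$ will be chosen with $3QY\le x$. Note that $r+s\le3QY$.

Each $p\in E$ is at least 5 and excludes $|S|$ classes of $m$ modulo $p$. Also, $1-4/p\ge e^{-9/p}$. By the fundamental lemma of the sieve \cite[theorem 2.5]{HalRic}, there is an absolute constant $u\ge2$ such that, for large $Y$, the number of $m\le Y$ not excluded by the primes $p\le Y^{1/u}$ in $E$ is at least
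$$ \frac Y2\prod_{p\in E,\ p\le Y^{1/u}}\Bigl(1-\frac{|S|}p\Bigr)\ge\kappa Y,\qquad\text{where }\kappa=\tfrac12e^{-9A}. $$

Next, suppose that $Q_sm+c_s=pt$ with $p>Y$. Then $t\le3Q$ and $\gcd(t,Q)=1$. Given $s$ and $t$, the prime $p$ is at most $3Q_sY/t$ and lies in a fixed reduced class modulo $Q_s$. By the Brun--Titchmarsh inequality and Mertens's theorem, the number of such $m$ is
$$ \ll\frac Q{\varphi(Q)}\frac Y{\log Y}\sum_{\substack{t\le3Q\\\gcd(t,Q)=1}}\frac1t
\le\frac Y{\log Y}\prod_{p\le3Q}\Bigl(1-\frac1p\Bigr)^{-1}\ll\frac{Y\log Q}{\log Y}. $$
Choose $K_0\ge2$, depending only on $A$, so that for $Y\ge Q^{K_0}$ this number is at most $\kappa Y/4$ and the sieve bound applies.

Finally, let $Y_j=Q^{K_0u^j}$ and $J=\lceil32A/\kappa\rceil$, and take $K$ so large that $3QY_J\le x$. For some $1\le j\le J$, the reciprocals of the primes of $E$ in $(Y_{j-1},Y_j]$ add up to at most $\kappa/32$. Put $Y=Y_j$, so that $Y^{1/u}=Y_{j-1}$. Each of these primes excludes at most $8Y/p$ values of $m$, so together they exclude at most $\kappa Y/4$. At least $\kappa Y/2$ values of $m$ survive.
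\end{proof}

\section{Decoupling}\label{sec:decoupling}

In this section we prove the following inequality.

\begin{proposition}\label{prop:decouple}
There is an absolute constant $C_0$ such that the following holds for $0<\delta<1/10$ and $H$ large in terms of $\delta$. Let $\cP$ be a set of primes in $[H^\delta,H]$ with $L=\sum_{p\in\cP}1/p\ge1$, and let $N\ge\exp((\log H)^{C_0})$ be an integer. For any integers $u_p$ and any $F\colon\Z\to[-1,1]$,
\begin{equation}\label{eq:decouple}
\Bigl|\frac1N\sum_{i=1}^N\sum_{p\in\cP}\Bigl(1_{i\equiv u_p\ (p)}-\frac1p\Bigr)F(i)F(i+p)\Bigr|\le C_0\sqrt L.
\end{equation}
\end{proposition}

Inequalities of this type originate with Helfgott and Radziwi\l\l\ \cite{HR}, and a version with arbitrary residues and composite steps is \cite[theorem 3.3]{TT25}. We give a proof of the precise form we need, since keeping $\delta$ fixed permits a short one. The trace method, the deletion of vertices, and the use of rank to count solutions of divisibility conditions all come from \cite{HR}. A standard symmetrization lets us avoid their sieve.

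Throughout this section, $o(1)$ refers to $H\to\infty$ with $\delta$ fixed. Note that $L\le\log(1/\delta)+1$.

\subsection{Independent residues}

Circuits below are built from negations and from AND and OR gates of unbounded fan-in. We use Braverman's theorem \cite{Braverman}: for each depth there is a $C'$ such that, if $t\ge(\log(s/\eta))^{C'}$, then the acceptance probability of a circuit of that depth and size $s$ changes by at most $\eta$ when uniform random bits are replaced by bits any $t$ of which are uniform. The next lemma and its proof are taken from \cite[\S\,3]{OpenAI}, with different parameters.

\begin{lemma}\label{lem:compare}
There is an absolute constant $C_1$ such that the following holds for large $H$. Let $n$ be uniform in $\{1,\dots,N\}$, where $N\ge\exp((\log H)^{C_1})$. Consider an event computed from tests $n\equiv c\pmod p$, $p\le H$, by a circuit of depth at most 10 and size at most $\exp((\log H)^3)$. Its probability changes by at most $\exp(-(\log H)^4)$ if the residues of $n$ are replaced by independent uniform residues.
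\end{lemma}

\begin{proof}
Let $B=\lceil(\log H)^5\rceil$. Encode the residue $n_p\in[0,p)$ by the first $B$ binary digits of $(n_p+\theta_p)/p$, where the $\theta_p$ are independent and uniform in $[0,1)$. For independent uniform residues, all these bits are independent and uniform. In either model, the bits determine all the residues except with probability at most $2H^22^{-B}$. Writing each test in disjunctive normal form, we obtain a circuit in the bits of bounded depth and size $e^{O(B)}$. Braverman's theorem applies to it with $\eta=2^{-B}$ and some $t=(\log H)^{O(1)}$.

Let $g$ be the density of the bits coming from $n$, with respect to the uniform law. Any $t$ bits involve primes whose product is at most $H^t$. So each Fourier--Walsh coefficient of $g$ of order between 1 and $t$ is $O(H^t/N)$. Let $g_0$ be the corresponding part of the expansion of $g$. There are at most $BH$ bits, so $|g_0|\le\eta$ if $C_1$ is large. As in \cite{AGM}, $(g-g_0+\eta)/(1+\eta)$ is then a probability density under which any $t$ bits are uniform, and it is within $O(\eta)$ of $g$ in $L^1$. The total error is $O(H^22^{-B})$.
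\end{proof}

\subsection{A random graph}

Let $W=\lfloor H^2\rfloor$ and $V=\{1,\dots,W\}$. Choose $n$ uniformly in $\{1,\dots,N\}$, and put $z_p=u_p-n\bmod p$. If $C_0$ is large, the average in \eqref{eq:decouple} equals
$$ \frac1W\,\E\sum_{p\in\cP}\ \sum_{v,\,v+p\in V}\Bigl(1_{v\equiv z_p\ (p)}-\frac1p\Bigr)F(n+v)F(n+v+p)+o(1). $$
Indeed, shifting $i$ by $v$ costs $O(WH/N)$, and omitting the terms with $v+p>W$ costs $O(HL/W)$. We treat even and odd $v$ separately, so fix a parity.

An \emph{edge} is a pair $e=\{v,v+p\}\subseteq V$, where $p\in\cP$ and $v$ has the chosen parity. Its \emph{color} is $p$ and its \emph{foot} is $v(e)=v$. Since the colors are odd, distinct edges of the same color are disjoint. Let the residues $z_p'$ be uniform, independent of each other and of $n$. Say that $e$ is \emph{present} if $v$ is congruent to $z_p$ or to $z_p'$ modulo $p$, and give it the weight
$$ w(e)=1_{v\equiv z_p\ (p)}-1_{v\equiv z_p'\ (p)}. $$
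Averaging $w(e)$ over $z_p'$ gives $1_{v\equiv z_p\ (p)}-1/p$. It is therefore enough to prove that
\begin{equation}\label{eq:cut}
\E\max_{F\colon V\to[-1,1]}\Bigl|\sum_{e=\{v,v'\}}w(e)F(v)F(v')\Bigr|\ll\sqrt L\,W.
\end{equation}

Set
$$ k=\lceil\log H\rceil,\qquad\ell=\Bigl\lfloor\frac{\delta\log H}{2\log(2L)}\Bigr\rfloor,\qquad d=\lceil4L\rceil. $$
Choose positive integers $m$ and $\rho$, depending only on $\delta$, such that for large $H$
\begin{equation}\label{eq:parameters}
m\lfloor\ell/2\rfloor\ge4k\qquad\text{and}\qquad4^{2k+1}(2L)^{2k}H^{-\delta\rho/2}\le H^{-1}.
\end{equation}
Put $R_0=3\rho+9^\rho\lceil2/\delta\rceil$ and $R=m^3R_0$.

A \emph{trail} is a walk with distinct edges. It is \emph{faulty} if it has length at most $\ell$ and repeats a vertex or a color. The \emph{excess} of a set of edges is its size minus the number of its colors. Call a vertex $v$ \emph{bad} if one of the following holds in the graph of present edges:
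\begin{enumerate}
\item[(B1)] $v$ has degree greater than $d$;
\item[(B2)] a faulty trail starts at $v$;
\item[(B3)] $v$ belongs to a connected subgraph that has at most $2k$ edges, contains no faulty trail, and has excess at least $R$.
\end{enumerate}

Let $Z$ be the number of present edges with a bad endpoint. Let $G$ be the graph of the other present edges, and let $M$ be its adjacency matrix with weights $w(e)$. The maximum in \eqref{eq:cut} is at most $Z+W(\tr M^{2k})^{1/2k}$. By Jensen's inequality, it suffices to show that
\begin{equation}\label{eq:goals}
\E Z\ll W\qquad\text{and}\qquad\E\tr M^{2k}\le(C_2L)^k
\end{equation}
for an absolute constant $C_2$.

There are $\exp(O(k^2))$ sets of at most $2k$ edges. The event that $v$ is bad says that, for some set in a fixed family of these, all its edges are present. Fix the $z_p'$, and expand the trace as a sum over closed walks. We see that $Z$ and $\tr M^{2k}$ are signed sums of $\exp(O(k^2))$ indicators of events covered by lemma \ref{lem:compare}. Their expectations thus change by $o(1)$ if we make the $z_p$ independent and uniform. We assume from now on that they are.

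\subsection{Bad vertices are rare}

An edge of color $p$ is present with probability at most $2/p$. Two edges $e,e'$ of color $p$ are both present with probability at most
\begin{equation}\label{eq:pair}
\frac2p\bigl(1_{p\mid v(e)-v(e')}+H^{-\delta}\bigr).
\end{equation}
Different colors are independent. Note also that steps along a walk go alternately up and down, so a walk is determined by its starting point and its sequence of colors.

\begin{lemma}\label{lem:B2}
A given vertex $v$ satisfies \emph{(B2)} with probability $o(1)$.
\end{lemma}

\begin{proof}
Consider a shortest faulty trail from $v$, with edges $e_1,\dots,e_j$ of colors $p_1,\dots,p_j$. The first $j-1$ colors are distinct.

If $p_j$ is a new color, then the trail ends at an earlier vertex. This leaves at most $\ell$ possibilities for $p_j$ once the other colors are given. The expected number of such trails of length $j$ is at most $2\ell(2L)^{j-1}H^{-\delta}$.

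Otherwise $p_j=p_i$ for some $i\le j-2$. The difference $v(e_j)-v(e_i)$ is a linear form in the colors, in which $p_{j-1}$ has coefficient $\pm1$. The divisibility condition in \eqref{eq:pair} therefore confines $p_{j-1}$ to one class modulo $p_i$, and the sum of $1/p_{j-1}$ over such a class is $O(H^{-\delta}\log H)$.

Summing over $i$ and $j$, the probability is $O(\ell^2(2L)^\ell H^{-\delta}\log H)$. This is $o(1)$ because $(2L)^\ell\le H^{\delta/2}$.
\end{proof}

\begin{lemma}\label{lem:B3}
A given vertex $v$ satisfies \emph{(B3)} with probability $o(1)$.
\end{lemma}

\begin{proof}
Take a subgraph as in (B3). Explore it from $v$, adding one edge at a time at a vertex already reached, and stop when the excess is exactly $R$. Give the far end of each added edge a new node, even if that vertex was reached before. This produces a rooted tree with at most $2k$ edges, whose paths correspond to trails. Partition its edges into \emph{classes} according to color.

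Call the tree with this partition a \emph{type}. The number of edges of a type exceeds the number of its classes by $R$, and no path of length at most $\ell$ meets a class twice. There are at most $4^{2k+1}(2k)^{2R}$ types.

Fix a type, and write $x_\lambda$ for the color of the class $\lambda$. The position of each node is $v$ plus a signed sum of the variables $x_\lambda$, with signs determined by $v$ and the tree. We must sum the probability that all the edges are present over the assignments of distinct primes $x_\lambda\in\cP$ under which distinct edges of the tree become distinct edges in $V$.

Cut the depth-first tour of the tree into at most $m$ parts of length at most $\ell$. This covers the tree by at most $m$ subtrees, each meeting every class at most once. In particular, each class has at most $m$ edges, so at least $R/m$ classes have more than one. By the pigeonhole principle, there are two of these subtrees and a set $K$ of $R_0$ classes such that each $\kappa\in K$ has an edge $e_\kappa$ in the first subtree and a different edge $e_\kappa'$ in the second. Write
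$$ \Lambda_\kappa=v(e_\kappa)-v(e_\kappa')=\sum_\lambda a_{\kappa\lambda}x_\lambda. $$
For all $\kappa,\kappa'\in K$ and all $\lambda$ we have
\begin{equation}\label{eq:coefficients}
|a_{\kappa\lambda}|\le m,\qquad|a_{\kappa\lambda}-a_{\kappa'\lambda}|\le2,\qquad|a_{\kappa\kappa}-a_{\kappa'\kappa}|\le1.
\end{equation}
The first bound holds because $\Lambda_\kappa$ is a signed sum along a path. For the others, write
$$ \Lambda_\kappa-\Lambda_{\kappa'}=\bigl(v(e_\kappa)-v(e_{\kappa'})\bigr)-\bigl(v(e_\kappa')-v(e_{\kappa'}')\bigr). $$
Each bracket is a signed sum along a path within one subtree, so its coefficients lie in $\{0,\pm1\}$. The variable $x_\kappa$ occurs in it only if the path ends by descending the edge of class $\kappa$ to its foot. So the coefficient of $x_\kappa$ in each bracket is $0$ or $-1$.

By \eqref{eq:pair}, the probability that all the edges are present is at most
$$ \sum_{K'\subseteq K}H^{-\delta|K\setminus K'|}\prod_\lambda\frac2{x_\lambda}\prod_{\kappa\in K'}1_{x_\kappa\mid\Lambda_\kappa}. $$
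We claim that each $K'$ contributes at most $(2L)^{2k}H^{-\delta\rho/2}$ to the sum over assignments. This is clear if $|K\setminus K'|\ge\rho$, so assume that $|K'|>R_0-\rho$. Consider the nonsingular square submatrices of $(a_{\kappa\lambda})$ whose row set $I\subseteq K'$ and column set $J$ are disjoint.

Suppose there is one of size $\rho$. Fix the variables outside $J$, which include the moduli $x_\kappa$ for $\kappa\in I$. Put $s=H^\delta/(\rho m)$. A half-open cube of side $s$ contains at most one vector $(x_\lambda)_{\lambda\in J}$ such that $x_\kappa\mid\Lambda_\kappa$ for all $\kappa\in I$. Indeed, if $y$ is the difference of two such vectors, then $\sum_{\lambda\in J}a_{\kappa\lambda}y_\lambda$ is a multiple of $x_\kappa$ of absolute value less than $H^\delta$. It thus vanishes for each $\kappa\in I$, and $y=0$. Splitting $[H^\delta,H]^J$ into such cubes, we find that the sum of $\prod_{\lambda\in J}2/x_\lambda$ over the solutions is at most
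$$ \Bigl(\sum_{0\le t\le H}\frac2{H^\delta+ts}\Bigr)^\rho\le\Bigl(\frac{4\log H}s\Bigr)^\rho\le H^{-\delta\rho/2}. $$
Summing over the other variables proves the claim in this case.

Otherwise, take such a submatrix of the largest size, possibly empty, so that $|I|=|J|<\rho$. Let $\kappa\in K'\setminus(I\cup J)$ and $\lambda\notin I\cup J\cup\{\kappa\}$. Adding row $\kappa$ and column $\lambda$ gives a singular matrix, so $a_{\kappa\lambda}$ is determined by $\lambda$ and by $(a_{\kappa\mu})_{\mu\in J}$. By \eqref{eq:coefficients}, the vector $(a_{\kappa\mu})_{\mu\in I\cup J}$ takes at most $9^\rho$ values. It is therefore constant on a set $K''\subseteq K'\setminus(I\cup J)$ of size at least $2/\delta$. It follows that, for every $\lambda$, the entries $a_{\kappa\lambda}$ with $\kappa\in K''\setminus\{\lambda\}$ have a common value $b_\lambda$. With $\Lambda=\sum_\lambda b_\lambda x_\lambda$, we get from \eqref{eq:coefficients} that
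$$ \Lambda_\kappa-\Lambda\in\{0,x_\kappa,-x_\kappa\}\qquad(\kappa\in K''). $$
If $x_\kappa\mid\Lambda_\kappa$ for all $\kappa\in K''$, then $\Lambda$ is divisible by $\prod_{\kappa\in K''}x_\kappa\ge H^2$. But $|\Lambda|\le2kmH<H^2$, so $\Lambda=0$. The feet of $e_\kappa$ and $e_\kappa'$ then differ by $0$ or $\pm x_\kappa$. The first is impossible because the edges are distinct, and the second because all feet have the same parity. So $K'$ contributes nothing, and the claim is proved.

Summing over types and over $K'$, and using \eqref{eq:parameters}, the probability of (B3) is at most $(2k)^{2R}2^{R_0}/H=o(1)$.
\end{proof}

We can now prove the first half of \eqref{eq:goals}. The degree $X$ of a vertex $v$ is a sum of independent Bernoulli variables, with mean $\mu\le2L$ and variance at most $2L$. If $X>4L$, then $X\le2(X-\mu)\le(X-\mu)^2/L$. Hence $\E X1_{X>d}\le2$. By the two lemmas and the Cauchy--Schwarz inequality, (B2) and (B3) add only $o(1)$ to $\E X1_{v\text{ bad}}$. Thus $\E Z\le3W$.

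\subsection{Closed walks}

Exchanging $z_p$ and $z_p'$ preserves the probability measure and the graph $G$, and it negates the weights of color $p$. So a closed walk that uses some color an odd number of times contributes 0 to $\E\tr M^{2k}$. It remains to count the closed walks of length $2k$ in $G$ that use every color an even number of times.

We only need three properties of $G$, all immediate from (B1)--(B3). Its degrees are at most $d$. It has no cycle of length at most $\ell$. Its connected subgraphs with at most $2k$ edges have excess less than $R$.

Cut the walk, at fixed times, into at most $m$ segments of length at most $\ell/2$. Read each segment in order and, whenever a step reverses the last uncancelled step of that segment, cancel both. Each step is now a survivor, the first step of a cancelled pair, or the second step of such a pair. Fix this labelling, in one of at most $3^{2k}$ ways.

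The survivors form a closed walk $\omega$ of some length $2j$, which again uses every color an even number of times. So $\omega$ has at most $j$ colors, and at most $j+R$ distinct edges. Given $\omega$, there are at most $d^{k-j}$ ways to restore the cancelled pairs.

Each segment has been reduced to a path of length at most $\ell/2$. If two such paths have two vertices in common, then they coincide between them, as otherwise $G$ would have a cycle of length at most $\ell$. So their common edges form a single subpath. Consequently, each reduced segment consists of at most $m$ stretches copied from earlier ones, in either direction, together with steps along edges not yet used by $\omega$. A copied stretch is specified by four times: those at which it begins and ends, and the corresponding times for its source. Hence there are at most $W(2k+2)^{4m^2}d^{j+R}$ possibilities for $\omega$.

Altogether,
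$$ \E\tr M^{2k}\le W\,3^{2k}(2k+2)^{4m^2}d^{k+R}. $$
Here $W\le e^{2k}$ and $d\le5L$, while $m$, $R$ and $d$ are bounded in terms of $\delta$. This gives the second half of \eqref{eq:goals} for large $H$, and completes the proof of proposition \ref{prop:decouple}. \qed

\section{Correlations with large shifts}\label{sec:correlations}

\subsection{Three known estimates}

The first is classical. It follows from Vinogradov's bound on the minor arcs and the Siegel--Walfisz theorem on the major arcs, see \cite[chapters 25 and 26]{Davenport}.

\begin{theorem}[Vinogradov]\label{thm:vinogradov}
For every $\eta>0$ there is a positive integer $U$ such that, for large $y$ and all real $\alpha$, either $|\sum_{p\le y}e(p\alpha)|\le\eta y/\log y$, or $\|u\alpha\|\le y^{-2/3}$ for some positive integer $u\le U$. Here $\|\cdot\|$ is the distance to the nearest integer.
\end{theorem}

The second is \cite[corollary 1.6]{KMTAP}, with $Q=q$ and $h=Jq$, in the range where it has no exceptional moduli.

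\begin{theorem}[Klurman--Mangerel--Ter\"av\"ainen]\label{thm:kmt}
Let $J\ge10$, $(\log J)^{-1/200}\le\xi\le1$, $X\ge Jq$ and $q\le X^{\xi^{200}}$. Suppose that, for every $z\ge J^{\xi^2}$, at most $\pi(z)/100$ primes $p\le z$ divide $q$. For any multiplicative $f\colon\Z^+\to[-1,1]$ there is a character $\chi$ modulo $q$ such that
$$ \int_X^{2X}\sum_{\substack{r\bmod q\\\gcd(r,q)=1}}\Bigl|\sum_{\substack{t<n\le t+Jq\\n\equiv r\ (q)}}f(n)-\chi(r)J\beta\Bigr|^2dt\ll\xi\varphi(q)XJ^2, $$
where $\beta=\frac q{3X\varphi(q)}\sum_{n\le3X}f(n)\chi(n)$ if $\chi$ is real, and $\beta=0$ otherwise.
\end{theorem}

The third is a form of Hal\'asz's theorem, \cite[corollary 2.2]{BGS}.

\begin{theorem}[Balog--Granville--Soundararajan]\label{thm:bgs}
Let $g$ be multiplicative with $|g|\le1$, let $q\le\sqrt y$, and let $1\le T\le\sqrt{\log y}$. Then
$$ \frac q{y\varphi(q)}\Bigl|\sum_{\substack{n\le y\\\gcd(n,q)=1}}g(n)\Bigr|\ll(1+\Gamma)e^{-\Gamma}+T^{-1/2}, $$
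where $\Gamma=\min_{|t|\le T}\sum_{p\le y,\,p\nmid q}(1-\operatorname{Re}g(p)p^{-it})/p$.
\end{theorem}

We use it as follows.

\begin{lemma}\label{lem:real}
Let $\eta>0$, let $y$ be large in terms of $\eta$, let $f\in\cM$, and let $\chi$ be a real character modulo $q\le\sqrt y$. If $|\sum_{n\le y}f(n)\chi(n)|\ge\eta y\varphi(q)/q$, then $\mathcal D(f,\chi;y)=O_\eta(1)$.
\end{lemma}

\begin{proof}
Implied constants may depend on $\eta$. Let $g=f\chi$. Theorem \ref{thm:bgs} gives a real $t=O(1)$ such that
\begin{equation}\label{eq:distance}
\sum_{p\le y,\ p\nmid q}\frac{1-g(p)\cos(t\log p)}p=O(1).
\end{equation}
We have $1-\cos2\theta\le4(1\pm\cos\theta)$ for either sign. Also, the prime divisors of $q$ exceeding $\log y$ have bounded reciprocal sum. Using the prime number theorem with its classical error term, we get
$$ \int_{\log\log y}^{\log y}\frac{1-\cos(2tu)}u\,du=\sum_{\log y<p\le y}\frac{1-\cos(2t\log p)}p+O(1)=O(1). $$
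If $|t|\log y\ge1$, the integral is at least $\log\min(|t|\log y,\ \log y/\log\log y)-O(1)$. As $y$ is large, it follows that $t=O(1/\log y)$. Hence $\sum_{p\le y}(1-\cos(t\log p))/p=O(1)$. Add this to \eqref{eq:distance}, and keep only the primes with $g(p)=-1$.
\end{proof}

\subsection{The proof of theorem \ref{thm:two}}\label{subs:twoproof}

For $|G|\le1$, $0\le j\le x$ and $p\le x$ we have
\begin{equation}\label{eq:invariance}
\begin{gathered}
\E_xG(n+j)=\E_xG(n)+O(j/x),\\
p\,\E_x1_{p\mid n}G(n/p)=\E_xG(n)+O(\log p/\log x).
\end{gathered}
\end{equation}
Write $\gamma(j)=\E_xf(n)f(n+j)$, and suppose that $|\gamma(h)|\ge\eps$.

Let $D=U!$, where $U$ is given by theorem \ref{thm:vinogradov} for $\eta=\eps/4$. Choose $\delta<1/10$ with $C_0/\sqrt{\log(1/\delta)}\le\eps/4$. Let $\xi\le1/2$ be a sufficiently small absolute multiple of $\eps$, and put $c=\xi^{200}/4$. Below, $o(1)$ refers to $x\to\infty$, uniformly in $f$ and $h\le x^c$. Set
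$$ H=\exp((\log\log x)^2),\qquad N=\lceil\exp((\log H)^{C_0})\rceil,\qquad J=\lfloor H^{\delta/4}\rfloor. $$
These three numbers are $x^{o(1)}$, and each eventually exceeds every fixed power of $\log x$. Let $\cP$ be the set of primes in $[H^\delta,H]$ that do not divide $h$. Since $h$ has $O(\log x)$ prime factors, the omitted primes have reciprocal sum $o(1)$, and $L=\log(1/\delta)+o(1)$.

\smallskip
\emph{Step 1: averaging over the shifts $ph$.} As in \cite{Tao16}, multiplicativity and \eqref{eq:invariance} give
$$ L\gamma(h)=\sum_{p\in\cP}\E_x1_{p\mid n}f(n)f(n+ph)+o(1). $$
Replace $n$ by $n+ih$ and average over $1\le i\le N$, at a cost of $O(HNh/x)=o(1)$. For fixed $n$, the condition $p\mid n+ih$ confines $i$ to one class modulo $p$. Proposition \ref{prop:decouple}, with $F(i)=f(n+ih)$ for $i\ge1$, yields
\begin{equation}\label{eq:step1}
\Bigl|L\gamma(h)-\sum_{p\in\cP}\frac{\gamma(ph)}p\Bigr|\le C_0\sqrt L+o(1).
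\end{equation}

\smallskip
\emph{Step 2: passing to short progressions.} Let $\nu$ be the probability measure on $\mathbb R/\Z$ with density
$$ \frac1N\,\E_x\Bigl|\sum_{i=1}^Nf(n+ih)e(i\alpha)\Bigr|^2. $$
By \eqref{eq:invariance}, $\int e(j\alpha)\,d\nu=\gamma(|j|h)+o(1)$ uniformly for $|j|\le H$. So the sum in \eqref{eq:step1} is $\int\Theta\,d\nu+o(1)$, where $\Theta(\alpha)=\sum_{p\in\cP}e(p\alpha)/p$.

Let $\mathfrak M=\{\alpha:\|D\alpha\|\le H^{-\delta/2}\}$. Outside $\mathfrak M$, the first alternative of theorem \ref{thm:vinogradov} holds for all $y\ge H^\delta$. Partial summation then gives $|\Theta(\alpha)|\le\eps L/4+o(1)$. On $\mathfrak M$ we use $|\Theta|\le L$. Now \eqref{eq:step1} implies that $\nu(\mathfrak M)\ge\eps/2-o(1)$.

On $\mathfrak M$ we have $|\sum_{j=1}^Je(jD\alpha)|=(1-o(1))J$. Put $w=Dh$. Expanding the square, we obtain
$$ \E_x\Bigl|\frac1J\sum_{j=1}^Jf(n+jw)\Bigr|^2=\int\Bigl|\frac1J\sum_{j=1}^Je(jD\alpha)\Bigr|^2d\nu+o(1)\ge\frac\eps4. $$
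Cover $(x,x^2]$ by dyadic intervals. For some $X_0\in[x,x^2]$ we then have
\begin{equation}\label{eq:step2}
\sum_{X_0<n\le2X_0}\Bigl|\sum_{j=1}^Jf(n+jw)\Bigr|^2\ge\frac\eps8X_0J^2.
\end{equation}

\smallskip
\emph{Step 3: finding the character.} For large $x$ we have $w\le x^{\xi^{200}/2}$. Consider
$$ \int_{X_0}^{2X_0}\sum_{r\bmod w}\Bigl|\sum_{\substack{t<n\le t+Jw\\n\equiv r\ (w)}}f(n)\Bigr|^2dt. $$
Each inner sum equals $\sum_{j=1}^Jf(n'+jw)$, where $n'$ is the member of the class $r$ in $(t-w,t]$. So the integral is $w$ times the left side of \eqref{eq:step2}, up to $O(w^2J^2)$. It is therefore at least $\eps wX_0J^2/10$.

Group the classes $r$ according to $q=w/\gcd(r,w)$, and divide $n$ and $t$ by $w/q$. By complete multiplicativity, this does not change the absolute values of the inner sums. Since $\sum_{q\mid w}\varphi(q)=w$, there is a $q\mid w$ such that, with $X=X_0q/w$,
\begin{equation}\label{eq:step3}
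\int_X^{2X}\sum_{\substack{r\bmod q\\\gcd(r,q)=1}}\Bigl|\sum_{\substack{t<n\le t+Jq\\n\equiv r\ (q)}}f(n)\Bigr|^2dt\ge\frac\eps{10}\varphi(q)XJ^2.
\end{equation}

Here $X\ge\sqrt x$, so $q\le X^{\xi^{200}}$. Also, $q$ has $O(\log x)$ prime factors, while $J^{\xi^2}\ge(\log x)^2$. Thus theorem \ref{thm:kmt} applies for large $x$. Comparing it with \eqref{eq:step3} gives $\eps/10\le2\beta^2+O(\xi)$. By the choice of $\xi$, we get $\beta^2\ge\eps/40$, and in particular $\chi$ is real. Lemma \ref{lem:real} gives $\mathcal D(f,\chi;3X)=O_\eps(1)$. Since the primes between $\sqrt x$ and $x$ have bounded reciprocal sum, $\mathcal D(f,\chi;x)=O_\eps(1)$ as well. \qed

\section{Forced patterns}\label{sec:forced}

\subsection{Three residues}\label{subs:triples}

If $f$ avoids $\{0,a,b\}$ and has small two-point correlations, then
$$ T(n)=f(n)f(n+a)f(n+b) $$
must be $-1$ almost always. For fixed shifts, results excluding this kind of behavior are known, see \cite{Teravainen}. The next identity does the job uniformly in $a$ and $b$.

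\begin{lemma}\label{lem:identity}
For every $f\in\cM$ and every positive multiple $n$ of 3,
$$ f(n+a+b)=f(3)\,T(n/3)\prod_{\substack{i,j\ge0\\i+j\le2}}T(n+ia+jb). $$
\end{lemma}

\begin{proof}
Modulo 2 we have
$$ (1+X+Y)(1+X+Y+X^2+XY+Y^2)\equiv1+X^3+Y^3+XY. $$
Let $X^iY^j$ stand for $f(n+ia+jb)$. It follows that the product over $i,j$ equals $f(n)f(n+3a)f(n+3b)f(n+a+b)$. The first three of these factors multiply to $f(3)T(n/3)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
If $(a,b)$ is exceptional, then $\Omega(a,b)=\infty$ by proposition \ref{prop:local} and \eqref{eq:necessary}. Suppose it is not, so that $S=\{0,a,b\}$ is admissible.

Let $\eps=10^{-8}$ and $J=10^8$. Take $D,A,c,x_0$ from theorem \ref{thm:two}, and then $K$ from proposition \ref{prop:close}. Let $x=b^{C/2}$. Since $b\ge2$, a large absolute constant $C$ ensures that $x\ge x_0$, $Jb\le x^c$ and $x\ge(2DJb^2)^K$. Below, $o(1)$ tends to 0 as $C\to\infty$, uniformly in $a$, $b$ and $f$.

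By lemma \ref{lem:translate}, it suffices to show that every $f\in\cM$ realizes $S$ at some $r\le x^2$. Suppose that $f$ does not. By proposition \ref{prop:close}, there is no real character $\chi$ of modulus at most $DJb$ with $\mathcal D(f,\chi;x)\le A$. So theorem \ref{thm:two} gives
\begin{equation}\label{eq:small}
|\E_xf(n)f(n+h)|<\eps\qquad(1\le h\le Jb).
\end{equation}
By \eqref{eq:invariance} and the Cauchy--Schwarz inequality,
$$ |\E_xf(n)|^2\le\E_x\Bigl|\frac1J\sum_{j=1}^Jf(n+j)\Bigr|^2+o(1)\le\frac1J+\eps+o(1), $$
so $|\E_xf(n)|\le2\cdot10^{-4}$.

For all $n\le x^2$ we have $(1+f(n))(1+f(n+a))(1+f(n+b))=0$. Expanding and averaging,
$$ 1+\E_xT(n)\le6\cdot10^{-4}+3\eps+o(1). $$
Regard $\E_x$ as a probability measure. The event $T(n)=1$ then has probability less than $10^{-3}$.

If $3\mid n$ and the seven values of $T$ in lemma \ref{lem:identity} all equal $-1$, then $f(n+a+b)=-f(3)$. Apply this at $n$, $n+3$, $n+6$ and $n+9$. By \eqref{eq:invariance}, with probability at least $1/3-28\cdot10^{-3}-o(1)>0.3$, the four values $f(n+a+b+3j)$, $0\le j\le3$, are equal. Therefore
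$$ \E_x\Bigl|\sum_{j=0}^3f(n+a+b+3j)\Bigr|^2\ge16\cdot0.3=4.8. $$
By \eqref{eq:small}, the left side is at most $4+12\eps+o(1)$. This is a contradiction.
\end{proof}

\subsection{A lower bound}

Although $\Omega(a,b)=1$ whenever $a+1$ and $b+1$ are squares, it is usually much larger.

\begin{proposition}\label{prop:lower}
For all $b$ outside a set of density 0, and all $0<a<b$, we have $\Omega(a,b)>\exp(\frac15\sqrt{\log b})$.
\end{proposition}

\begin{proof}
Let $B$ be large and $R=\exp(\frac14\sqrt{\log B})$. Suppose that every prime $p>R$ has even exponent in $n\le3B$. Then either $n$ is divisible by the square of a prime exceeding $R^3$, or all its prime factors are at most $R^3$. There are $O(B/R^2)$ such $n$, by the bound $\Psi(y^u,y)\ll y^ue^{-u/2}$ for smooth numbers \cite[chapter III.5]{Tenenbaum}.

So, for all but $O(B/R)$ integers $b\in[B,2B]$, each $b+r$ with $1\le r\le R$ has a prime factor $p_r>R$ with odd exponent. This prime divides none of the other numbers $b+r'$ with $1\le r'\le R$. Let $f\in\cM$ be $-1$ at the primes $p_r$ and $1$ at all other primes. Then $f(b+r)=-1$ for all $1\le r\le R$, and $\Omega(a,b)>R$ by lemma \ref{lem:translate}.
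\end{proof}

\subsection{Four residues}\label{subs:four}

Here the shifts are fixed, and we can quote what we need. Recall that the logarithmic and doubly logarithmic densities are defined using the weights $1/n$ and $1/(n\log n)$, respectively. By partial summation, a set of logarithmic density 1 also has doubly logarithmic density 1.

\begin{theorem}\label{thm:fixed}
Let $f\in\cM$ satisfy $\mathcal D(f,\chi;\infty)=\infty$ for every real character $\chi$. For a finite nonempty set $I$ of nonnegative integers, put $c_I(x)=\frac1x\sum_{n\le x}\prod_{s\in I}f(n+s)$.
\begin{enumerate}
\item If $|I|=1$, then $c_I(x)\to0$.
\item If $|I|=2$, then $c_I(x)\to0$ along a set of logarithmic density 1.
\item There is a set of upper doubly logarithmic density 1 along which $c_I(x)\to0$ for all $I$ with $|I|=3$.
\end{enumerate}
\end{theorem}

\begin{proof}
Item (1) is Wirsing's theorem, see \cite[chapter III.4]{Tenenbaum}. Item (2) is \cite[corollary 1.13]{TT19}. The hypothesis there is that
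$$ \inf_{|t|\le x}\sum_{p\le x}\frac{1-\operatorname{Re}f(p)\overline{\chi(p)}p^{-it}}p\longrightarrow\infty $$
for every character $\chi$; for real $f$ this follows from our hypothesis by \cite[lemma C.1]{MRT}. Item (3) is \cite[corollary 1.4]{KMTElliott}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:four}]
The condition is necessary by \eqref{eq:necessary}.

Next, every $S$ of size 4 is admissible at every prime $p\ge127$. For signs that are trivial on the units this is clear, so consider the others. If $S$ meets four classes modulo $p$, then the Hasse--Weil bound gives
$$ \sum_{x\bmod p}\ \prod_{s\in S}\Bigl(1+\leg{x+s}p\Bigr)\ge p-7-10\sqrt p>0, $$
and we conclude by \eqref{eq:free}. If $S$ lies in three classes, apply \eqref{eq:hasse} to these classes. The values of $x$ at which one of the symbols vanishes contribute at most 12. So some $x$ makes all the $x+s$ nonzero residues.

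Suppose now that $S$ is admissible, and that some $f\in\cM$ never realizes it. By proposition \ref{prop:close}, $f$ satisfies the hypothesis of theorem \ref{thm:fixed}. Let $b=\max S$ and $P=(2^b)!$. Intersecting finitely many of the sets in that theorem, we find an unbounded set of $x$ along which $c_I(x)\to0$ for $I=\{0,P\}$ and for all nonempty proper subsets $I$ of $S$. Since $\prod_{s\in S}(1+f(n+s))$ vanishes identically, $c_S(x)\to-1$ along this set.

The relation $\prod_{s\in S}f(n+s)=-1$ says that $(f(n+1),\dots,f(n+b))$ is the image of $(f(n),\dots,f(n+b-1))$ under a fixed permutation of $\{-1,1\}^b$. If it holds at $n,n+1,\dots,n+P-1$, then $f(n+P)=f(n)$. Therefore $c_{\{0,P\}}(x)\to1$ along our set, a contradiction. By lemma \ref{lem:translate}, $\Omega(S)$ is finite.
\end{proof}

For example, $\Omega(a,b,c)$ is finite whenever $a,b,c$ are squares, since a large even power of $p$ witnesses admissibility at $p$. On the other hand, $\Omega(1,6,7)=\infty$, because every translate of $\{0,1,6,7\}$ contains a nonresidue modulo 11. This happens even though each of its three-element subsets is forced, by theorem \ref{thm:main}.

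\section{Open questions}\label{sec:questions}

There is a wide gap between theorem \ref{thm:main} and proposition \ref{prop:lower}. Our method only sees values of $r$ much larger than $b$.

\begin{question}
Is $\Omega(a,b)=O(b)$ for the pairs that are not exceptional? Is it even $b^{o(1)}$?
\end{question}

The proof of theorem \ref{thm:four} gives no bound. For three terms, avoiding the pattern forced an almost exact multiplicative relation, which lemma \ref{lem:identity} could refute. For four terms, small two-point correlations do not force such a relation.

\begin{question}
Given $k\ge4$, is there a $C_k$ such that $\Omega(S)\le(\max S)^{C_k}$ for every admissible pattern $S$ of size $k$?
\end{question}

\end{document}
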